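\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[subsection]{Remark}
\newtheorem{question}[subsection]{Question}
\numberwithin{equation}{subsection}

\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\vdim}{vdim}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\adj}{adj}

\begin{document}

\title{Degenerations of Fano varieties in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\mathcal X\to S$ be a projective morphism to a smooth variety over an arbitrary field, and suppose its generic fibre is a smooth Fano variety. We prove that every fibre contains a geometrically irreducible subvariety. In characteristic $0$ this is a theorem of Koll\'ar. In characteristic $p$, Starr proved it when the generic fibre is separably rationally connected and the residue field contains $\overline{\mathbb F}_p$. We remove both assumptions. The proof uses neither resolution of singularities nor a vanishing theorem. Its main step is a convexity property of the weights of arcs on the canonical bundle, which we obtain by letting arcs collide.
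\end{abstract}

\maketitle

\section{Introduction}

\subsection{Degenerate fibres of Fano families}
Let $k$ be a field. By a \emph{Fano variety} over $k$ we mean a smooth, projective, geometrically connected $k$-variety with ample anticanonical bundle. A degeneration of Fano varieties may break into components which are permuted by the Galois group, and one asks whether it nevertheless contains a geometrically irreducible subvariety. The question goes back to Ax \cite[Problem 3]{Ax}, who asks whether a form of degree $d$ in more than $d$ variables over a perfect PAC field has a nontrivial zero. Here a field is \emph{PAC} if every geometrically integral variety over it has a rational point.

In characteristic $0$, Koll\'ar \cite[Theorem 3]{K2} proves that every degeneration of Fano varieties contains a geometrically irreducible subvariety, and Hogadi-Xu \cite{HX} extend this to rationally connected varieties. In the last remark of \cite{K2}, Koll\'ar names two obstacles in characteristic $p$: resolution of singularities is unknown, and the Kawamata-Viehweg vanishing theorem is false. Several cases have been treated by other means. For finite residue fields there are the congruences of Esnault \cite{E} and Fakhruddin-Rajan \cite{FR}. For residue fields containing $\overline{\mathbb F}_p$, Fried-Jarden \cite[Theorem 21.3.6]{FJ} treat complete intersections, and Starr \cite{S1, S2} treats separably rationally connected varieties. Bernasconi-Filipazzi \cite{BF} treat three-dimensional total spaces when $p>5$. We prove Koll\'ar's theorem in every dimension and every characteristic, with no condition on the residue field.

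\begin{theorem}\label{thm0}
Let $S$ be a smooth irreducible variety over a field, and let $\mathcal X\to S$ be a projective morphism whose generic fibre is a Fano variety. Then for every point $s\in S$, the fibre $\mathcal X_s$ contains a closed subvariety which is geometrically irreducible over the residue field of $s$.
\end{theorem}

Applied to linear systems, this gives the following.

\begin{theorem}\label{thm00}
Let $W$ be a smooth, projective, geometrically connected variety over a field $k$. Let $L_1,\ldots,L_a$ be very ample line bundles on $W$ such that $a<\dim W$ and $(\omega_W\otimes L_1\otimes\cdots\otimes L_a)^{-1}$ is ample. Then the common zero locus of arbitrary sections of $L_1,\ldots,L_a$ contains a geometrically irreducible $k$-subvariety. If $k$ is perfect and PAC, it has a $k$-point.
\end{theorem}

\begin{remark}
(i) In Theorem \ref{thm0} the generic fibre need not be separably rationally connected, and nothing is assumed about the singularities of $\mathcal X$ or $\mathcal X_s$.

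(ii) The same conclusion holds for a flat projective scheme with Fano generic fibre over any discrete valuation ring containing a field. Indeed, such a ring is a filtered colimit of smooth algebras over its prime field \cite{P}. The flat family descends to one of them, and the locus of Fano fibres is open.

(iii) Theorem \ref{thm00} applies to hypersurface sections of degree less than $N$ of a Grassmannian of subspaces of $k^N$, when this Grassmannian has dimension at least $2$. The case of projective space is the assertion in Ax's problem. Ampleness cannot be weakened to triviality: the norm form of a separable extension of degree $N+1$ defines $N+1$ conjugate hyperplanes in $\mathbb P^N$ with empty intersection.
\end{remark}

The subvariety we find is determined by arcs of nearly minimal weight. We now introduce the notions needed to say this precisely.

\subsection{The punctured canonical bundle}\label{setup}
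Let $C$ be a smooth connected affine curve over $k$, let $o\in C(k)$, and let $\pi\in\mathcal O(C)$ have divisor $o$. Put $C^*=C-\{o\}$. Let $X\to C^*$ be a smooth projective morphism whose fibres are Fano varieties of dimension $n-1\geq 1$, and put $\omega=\omega_{X/C^*}$. Fix a positive integer $r$ invertible in $k$ and sections $f_0,\ldots,f_N$ of $\omega^{-r}$ which embed $X$ in $\mathbb P^N\times C^*$. Let $X_o\subset\mathbb P^N_k$ be the fibre at $o$ of the closure of $X$ in $\mathbb P^N\times C$.

Let $Y$ be the total space of $\omega$ with the zero section removed. It is smooth of relative dimension $n$ over $C^*$, and $\mathbb G_m$ acts on it by scaling. The ring
$$\mathcal O(Y)=\bigoplus_{e\geq 0}H^0(X,\omega^{-e})$$
is finite over $\mathcal O(C^*)[f_0,\ldots,f_N]$, and $Y$ is the open subscheme of $\Spec\mathcal O(Y)$ where the $f_i$ do not all vanish. Since $r$ is invertible, the morphism $(f_0,\ldots,f_N):Y\to\mathbb A^{N+1}\times C^*$ is unramified. Let $\eta\in\Omega^n_{Y/C^*}$ be the differential of the tautological $(n-1)$-form. If a point of $Y$ is written $\xi_0\,d\xi_1\wedge\cdots\wedge d\xi_{n-1}$ in local coordinates, then $\eta=d\xi_0\wedge\cdots\wedge d\xi_{n-1}$. So $\eta$ vanishes nowhere and is homogeneous of degree $1$. We use the same letters for the base changes of these objects to an algebraic closure $\bar k$.

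\subsection{Arcs and their weights}\label{arcs}
Let $K\subset L$ be algebraically closed fields. For $a\in L((t))^n$, write $a\bmod t^j$ for the collection of its coefficients in degrees less than $j$, and put
$$\kappa(a/K)=\lim_{j\to\infty}\Big(nj-\trdeg_K K(a\bmod t^j)\Big)\in\mathbb Z\cup\{\infty\}.$$
The sequence on the right is nondecreasing. Let $V$ be a smooth $K((t))$-variety of dimension $n$ with a nowhere vanishing $n$-form $\eta$, and let $y\in V(L((t)))$. Choose \'etale coordinates $x=(x_1,\ldots,x_n)$ near $y$ and write $dx_1\wedge\cdots\wedge dx_n=J\eta$. The \emph{weight} of $y$ over $K$ is
$$w(y)=\kappa(x(y)/K)-\ord J(y).$$
By Lemma \ref{change}, it does not depend on $x$.

Suppose $K\supset\bar k$. A \emph{branch} over $K$ is a smooth connected affine $K$-curve $B$, with a nonconstant morphism $B\to C_K$ and an \'etale function $u:B\to\mathbb A^1$, such that $u$ and $\pi$ vanish at one and the same point $o_B$ and nowhere else. Its \emph{degree} is $m=\ord_{o_B}\pi$. An \emph{arc} on $B$ is a point $y\in Y(L((u)))$ lying over $\Spec L((u))\to B\to C$, for some algebraically closed $L\supset K$. We put $m(y)=m$, and we let $w(y)$ be its weight over $K$. The arc is \emph{admissible} if $w(y)<\infty$ and $\ord f_i(y)\geq 0$ for all $i$. Define
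$$w_0=\inf_y\frac{w(y)}{m(y)},$$
where $y$ runs over the admissible arcs on all branches over all fields $K$.

For $g\in\bar k[T_0,\ldots,T_N]$, write $g(y)=g(f_0(y),\ldots,f_N(y))$. For a closed subset $Z\subset\mathbb P^N_{\bar k}$, let $I_Z$ be the ideal generated by the forms of positive degree vanishing on $Z$, and put $\ord_Z(y)=\min_{g\in I_Z}\ord g(y)$. We call $Z$ \emph{heavy} if there exist $\epsilon>0$ and a sequence of admissible arcs $y_\nu$ such that
$$m(y_\nu)\to\infty,\qquad \frac{w(y_\nu)}{m(y_\nu)}\to w_0,\qquad \ord_Z(y_\nu)\geq\epsilon\, m(y_\nu).$$

\begin{theorem}\label{thm}
Keep the notation of \ref{setup} and \ref{arcs}.

(i) The number $w_0$ is finite.

(ii) Let $\mathcal G$ be a finite set of forms of positive degree in $\bar k[T_0,\ldots,T_N]$. For $i=1,2$, let $y_i$ be an admissible arc, and let $\beta_i(g)\geq 0$ be real numbers such that $\ord g(y_i)\geq\beta_i(g)m(y_i)$ for all $g\in\mathcal G$. Then there is an admissible arc $y$ with $m(y)\geq 2m(y_1)$ such that
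$$\frac{w(y)}{m(y)}\leq\frac12\Big(\frac{w(y_1)}{m(y_1)}+\frac{w(y_2)}{m(y_2)}\Big),\qquad
\frac{\ord g(y)}{m(y)}\geq\frac{\beta_1(g)+\beta_2(g)}2\quad(g\in\mathcal G).$$

(iii) There is a smallest heavy closed subset of $\mathbb P^N_{\bar k}$. It is the inverse image of a geometrically irreducible closed $k$-subvariety of $X_o$.
\end{theorem}

\begin{proposition}
Theorem \ref{thm} implies Theorems \ref{thm0} and \ref{thm00}.
\end{proposition}

\begin{proof}
In Theorem \ref{thm0}, extend scalars to the residue field $k$ of $s$, so that $s$ becomes a rational point. The family is smooth with Fano fibres over a dense open subset $S^\circ$. We may assume $s\notin S^\circ$. After shrinking $S$, choose an \'etale map $S\to\mathbb A^d$ sending $s$ to $0$. The image of $S-S^\circ$ lies in a hypersurface, and for large $a$ this hypersurface does not contain the curve $\pi\mapsto(\pi,\pi^a,\ldots,\pi^{a^{d-1}})$. Let $C$ be a small neighbourhood of $o=s$ in the inverse image of this curve. We may replace $S$ by $C$. Put $X=\mathcal X|_{C^*}$. If $X\to C^*$ has relative dimension $0$, it gives a section of $\mathcal X\to C$, and we are done.

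Otherwise, embed $\mathcal X$ in a projective space over $C$ by sections $h_i$ of a line bundle $H$. Choose $r$ invertible in $k$ such that $\omega^{-r}\otimes H^{-1}|_X$ is generated by sections $h_j'$, and take the products $h_ih_j'$ as $f_0,\ldots,f_N$. By the Segre embedding, the closure of $X$ in $\mathbb P^N\times C$ maps to $\mathcal X$. So $X_o$ maps to $\mathcal X_s$. The image of the subvariety in Theorem \ref{thm} (iii) is geometrically irreducible.

For Theorem \ref{thm00}, take the universal zero locus over the affine space $\prod_iH^0(W,L_i)$. Its generic fibre is a Fano variety by Bertini's theorems and adjunction. Over a perfect field, a reduced geometrically irreducible variety is geometrically integral.
\end{proof}

Part (iii) of Theorem \ref{thm} follows quickly from parts (i) and (ii). To prove (ii), we express weights in section $2$ through local dimensions of a scheme of jets along moving divisors. In section $3$ we put these schemes in families and use the semicontinuity of fibre dimension. A chain of rational curves lets us degenerate $y_1$ until it is proportional to $y_2$, and proportional arcs can be made to collide.

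Several ingredients come from earlier work. The use of codimensions of sets of arcs in place of discrepancies is due to Musta\c t\u a \cite{M}, and to Zhu \cite{Z} in characteristic $p$. Our weight is an arc version of the weight function in \cite{MN}, and Lemma \ref{change} is a form of the change of variables formula of Kontsevich and Denef-Loeser \cite{DL}. The scheme in \ref{jets} is a global form of Drinfeld's finite dimensional model \cite{D} for the theorem of Grinberg-Kazhdan \cite{GK}. Letting points collide is the fusion procedure of Beilinson-Drinfeld \cite{BD}. In characteristic $0$, Xu-Zhuang \cite{XZ} obtain a convexity of a similar kind from multiplier ideals.

\section{Jets along moving divisors}

\begin{lemma}\label{change}
The weight defined in \ref{arcs} is independent of the \'etale coordinates.
\end{lemma}

\begin{proof}
Let $L'$ be an algebraically closed field between $K$ and $L$. A finite extension of $L'((t))$ inside $L((t))$ has the same uniformizer and the same residue field, so it is trivial. Hence a point of $V(L((t)))$ whose \'etale coordinates lie in $L'((t))$ is defined over $L'((t))$.

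Let $x$ and $x'$ be two systems of coordinates. By this observation, the coefficients of $x(y)$ and of $x'(y)$ generate fields with the same algebraic closure $L_1$. Truncating $(\partial x'/\partial x)(y)$, we get a matrix $A$ of Laurent polynomials over $L_1$ with $A^{-1}(\partial x'/\partial x)(y)\equiv 1\bmod t$. Let $L_0$ be the algebraic closure of the field generated over $K$ by its coefficients, and put $x''=A^{-1}x'$.

By the inverse function theorem, for large $j$ there is a neighbourhood of $y$ which $x$ and $x''$ map bijectively onto the balls $x(y)+t^jL[[t]]^n$ and $x''(y)+t^jL[[t]]^n$, and the resulting bijection of balls is an isometry. Let $i\geq j$, and let $y'$ be the point of this neighbourhood for which $x(y')$ is the truncation of $x(y)$ below degree $i$. Then $x''(y')\equiv x''(y)\bmod t^i$. By the observation above, $x''(y)\bmod t^i$ is algebraic over $L_0(x(y)\bmod t^i)$. The same holds with $x$ and $x''$ interchanged. Thus $\kappa(x''(y)/L_0)=\kappa(x(y)/L_0)$.

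Matrices in $\mathrm{GL}_n(L_0[[t]])$ preserve $\kappa(\,\cdot\,/L_0)$. Multiplying one coordinate by $t$ raises it by $1$, because $\sum j_i-\trdeg_{L_0}L_0(a_1\bmod t^{j_1},\ldots,a_n\bmod t^{j_n})$ is nondecreasing in each $j_i$. The Smith normal form of $A$ now gives
$$\kappa(x'(y)/L_0)=\kappa(x(y)/L_0)+\ord\det A.$$
Since $L_0\subset L_1$, replacing $L_0$ by $K$ lowers both values of $\kappa$ by $\trdeg_KL_0$. Finally $\ord\det A=\ord J'(y)-\ord J(y)$.
\end{proof}

\subsection{}\label{rules}
We record two consequences. Scaling by $t^\beta$ is an automorphism of $Y$ over $K((t))$ which multiplies $\eta$ by $t^\beta$. Therefore
\begin{equation}\label{scale}
w(t^\beta y)=w(y)+\beta\qquad(\beta\in\mathbb Z).
\end{equation}
If $y\in Y(L[[t]])$ lies over a morphism $\Spec K[[t]]\to C^*$, we may use coordinates which are \'etale at $y(0)$, and we get
\begin{equation}\label{smooth}
w(y)=\sup_{j\geq 1}\Big(nj-\trdeg_KK(y\bmod t^j)\Big).
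\end{equation}

\subsection{Charts}\label{chart}
Let $\mathcal G$ be a finite set of forms of positive degree containing $T_0,\ldots,T_N$. We regard its elements as functions on $Y$. Let $\Xi$ be a nonempty finite set of points of the $\bar k$-scheme $Y$, not necessarily closed.

Choose $n$ general $\bar k$-linear combinations $x=(x_1,\ldots,x_n)$ of the $f_i$. They are \'etale coordinates over $C^*$ at the points of $\Xi$. Write $dx_1\wedge\cdots\wedge dx_n=J\eta$. Let $z=(z_1,\ldots,z_c)$ be homogeneous generators of positive degree of the $\mathcal O(C^*)$-algebra $\mathcal O(Y)$, chosen so as to include $J$ and all elements of $\mathcal G$. Then $(x,z)$ embeds $\Spec\mathcal O(Y)$ in $\mathbb A^{n+c}\times C^*$, and its ideal is homogeneous for the induced grading.

In every large degree there is a homogeneous polynomial vanishing at no point of $\Xi$. Multiply generators of the ideal by such polynomials to make their degrees equal, take $c$ general linear combinations, and clear denominators. We obtain homogeneous polynomials $F=(F_1,\ldots,F_c)$ in $\mathcal O(C)[x,z]$ which vanish on $Y$, such that
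$$D=\det(\partial F/\partial z)$$
vanishes at no point of $\Xi$. The scheme $\{F=0,\ \pi D\neq0\}$ is smooth of relative dimension $n$, so $Y\cap\{D\neq 0\}$ is open in $\{F=0\}$. Its complement is closed and $\mathbb G_m$-stable. Choose a homogeneous polynomial $H$ vanishing on this complement and at no point of $\Xi$, and put
$$\Delta=\pi DJH,\qquad U=\{F=0,\ \Delta\neq 0\}.$$
Then $U$ is a $\mathbb G_m$-stable open subscheme of $Y$ containing $\Xi$, and $x$ is \'etale on it. We call $(x,z)$ the \emph{coordinates} of this chart. We also fix an integer $\rho\geq 3$.

\subsection{The scheme of jets}\label{jets}
Let $\Gamma\to\Sigma$ be a smooth quasi-projective relative curve over a $K$-variety $\Sigma$, with a morphism $\Gamma\to C_K$ such that $\pi$ has finitely many zeros on each fibre. For each $g\in\mathcal G$, let $\theta_g\in\mathcal O(\Gamma)$ be a divisor of $\pi^{\rho-1}$. Let $M(\Gamma/\Sigma,\theta)$ be the $\Sigma$-scheme of triples $P=(Q,x,z)$, where $Q\subset\Gamma$ is an effective divisor, finite and flat over the base, and $(x,z)\in\mathcal O(\rho Q)^{n+c}$ satisfies the following conditions:
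\begin{enumerate}
\item $\Delta(x,z)$ generates the ideal of $Q$ in $\mathcal O(\rho Q)$;
\item $\adj(\partial F/\partial z)\cdot F$ vanishes at $(x,z)$;
\item $(\Delta^\rho/\theta_g)\cdot g$ vanishes at $(x,z)$ for every $g\in\mathcal G$.
\end{enumerate}
Here $\mathcal O(\rho Q)$ is the ring of functions on the finite scheme $\rho Q$, and $\adj$ denotes the adjugate matrix. For fixed $\deg Q$, this is a locally closed subscheme of a vector bundle over the Hilbert scheme of $\Gamma/\Sigma$. In particular it is of finite type. At a geometric point, condition (3) says that $\ord g\geq\ord\theta_g$ at every point of $Q$.

For a factor $R$ of $\Delta$ and a geometric point $P$, put $\deg_PR=\dim\mathcal O(Q)/(R(x,z))$. The functions $\deg_PR$ and $\deg_P(\Delta/R)$ are upper semicontinuous, and their sum is $\deg Q$. So both are locally constant. Hence
$$\vdim P=n\rho\deg Q+c\deg_PD-\deg_PJ$$
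is locally constant as well. When $\Sigma=\Spec K$ and $P$ is a $K$-point, we define the \emph{defect}
$$\delta(P)=\vdim P-\dim_PM(\Gamma,\theta).$$
It does not change when $K$ is enlarged.

\subsection{}\label{local}
A deformation of $P$ over an Artin local $K$-algebra is the same as a collection of deformations of its restrictions to the points of $Q$. These involve only the formal completion of $\Gamma$ at each point, its morphism to $C$, and the ideals $(\theta_g)$. Since local dimension is determined by the completed local ring, $\delta(P)$ is the sum of the defects of these restrictions, and each summand is unchanged by an \'etale morphism of curves over $C$. Conditions (1)-(3) are homogeneous, so each summand is also unchanged if the jet is scaled by a unit of the completed local ring of $\Gamma$.

\subsection{}\label{hensel}
Consider a geometric point $P$ and a point of $Q$ of multiplicity $d$, with local parameter $t$. Lift $(x,z)$ to power series. Put $A=(\partial F/\partial z)(x,z)$ and $e=\ord\det A$. Then $e\leq d$, and (2) says that $A^{-1}F(x,z)\equiv0\bmod t^{\rho d-e}$. The map $\zeta\mapsto\zeta-A^{-1}F(x,z+\zeta)$ is a contraction on the vectors divisible by $t^{\rho d-e}$, because $\rho d-e\geq 2d>e$. So there is a solution of
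$$F(x,\tilde z)=0,\qquad \tilde z\equiv z\bmod t^{\rho d-e}.$$
We call $(x,\tilde z)$ a \emph{lift} of the jet. It is a point of $U$ over the field of Laurent series. The factors of $\Delta$ have the same orders on it as on the jet, and $\ord g\geq\ord\theta_g$ still holds, since $\ord\theta_g\leq(\rho-1)d$.

Conversely, Taylor's formula shows that $(x,\tilde z+\zeta)$ satisfies (1)-(3) for every $\zeta$ divisible by $t^{\rho d-e}$. As $U$ has only finitely many points above a given $x$, the jets with given $x\bmod t^{\rho d}$ form a finite union of affine spaces of dimension $ce$.

\begin{lemma}\label{good}
Let $\Gamma$ be a curve over $K$ as in \ref{jets}, and let $t$ be a local parameter at a closed point above $C^*$. Let $y\in Y(K[[t]])$ lie over this formal disc, with $0<d=\ord\Delta(y)<\infty$. Then the point $P$ given by $y\bmod t^{\rho d}$ satisfies $\delta(P)\leq0$.
\end{lemma}

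\begin{proof}
We may assume that $\Gamma$ maps to $C^*$. The pairs $(Q,y')$, where $Q$ is a divisor of degree $d$ and $y':\rho Q\to Y$ is a morphism over $C$, form a smooth scheme of dimension $d+n\rho d$. Condition (1) amounts locally to $d$ equations and an open condition. So the locus where it holds has a reduced irreducible component $N_1$ of dimension at least $n\rho d$ passing through the jet of $y$. The vectors $\zeta\in\mathcal O(\rho Q)^c$ with $D(y')\zeta=0$ form a vector bundle $N_2$ of rank $c\deg_PD$ over $N_1$. Each $y'$ extends to formal discs, since $Y$ is smooth. So by \ref{hensel} we have a morphism
$$N_2\to M(\Gamma,\theta),\qquad (Q,y',\zeta)\mapsto(Q,x(y'),z(y')+\zeta),$$
whose image contains $P$. It suffices to show that its closed fibres have dimension at most $\deg_PJ$.

On such a fibre, $Q$ and $x(y')$ are fixed and $y'$ determines $\zeta$. Take a point of the fibre with values in some $L\supset K$, and restrict $y'$ to one point of $\rho Q$, of length $j$. Extend it to $\tilde y\in Y(L'[[t]])$ by using new independent variables as the higher coefficients of coordinates \'etale at $y'(0)$. By (\ref{smooth}), $w(\tilde y)=nj-\trdeg_KK(y')$. Since $x(\tilde y)\bmod t^j$ is defined over $K$, the coordinates $x$ give $w(\tilde y)\geq nj-\ord J(\tilde y)$. Thus $\trdeg_KK(y')\leq\ord J(\tilde y)$. Summing over the points of $Q$ gives the bound.
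\end{proof}

\subsection{Marked arcs}\label{marked}
Let $B$ be a branch of degree $m$ over $K$. A \emph{marked arc} on $B$ is a pair $(y,b)$, where $y\in U(K((u)))$ is an arc whose coordinates lie in $K[[u]]$, and $b:\mathcal G\to\mathbb Z_{\geq0}$ satisfies
$$b(g)\leq\ord g(y),\qquad b(g)\leq(\rho-1)m.$$
Put $d=\ord\Delta(y)$ and $\theta_g=u^{b(g)}$. Then $y\bmod u^{\rho d}$ is a $K$-point of $M(B,\theta)$ with $Q=d\cdot o_B$. We denote its defect by $\delta(y,b)$.

\begin{proposition}\label{compare}
Let $B$ be a branch over $K$.

(i) Let $y\in U(L((u)))$ be an arc on $B$ such that $(y,b)$ is a marked arc on $B_L$. Then $\delta(y,b)\leq w(y)$, the weight being taken over $K$.

(ii) Let $(y,b)$ be a marked arc on $B$. Then there is an admissible arc $y'$ on $B$ such that $w(y')\leq\delta(y,b)$ and $\ord g(y')\geq b(g)$ for all $g\in\mathcal G$.
\end{proposition}

\begin{proof}
In both parts, let $P$ be the jet of $y$.

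(i) Put $e=\ord D(y)$. Add to $z(y)\bmod u^{\rho d}$ a generic vector divisible by $u^{\rho d-e}$. By \ref{hensel}, we get a point of the $K$-scheme $M(B,\theta)$ whose closure contains the image of $P$. The dimension of this closure is at least
$$\trdeg_KK(x(y)\bmod u^{\rho d})+ce\geq n\rho d-\kappa(x(y)/K)+ce=\vdim P-w(y).$$

(ii) Let $P'=(Q',x,z)$ be a geometric generic point of an irreducible component of maximal dimension through $P$. Since $\deg_{P'}\pi=\deg_P\pi>0$, the divisor $Q'$ contains $o_B$. Write $Q'=\sum_{\nu\geq 0} d_\nu q_\nu$ with $q_0=o_B$. Let $K_\nu$ be the algebraic closure of $K(q_\nu)$, let $\epsilon_\nu=\trdeg_KK_\nu\in\{0,1\}$, and let $t_\nu=u-u(q_\nu)$. At each $q_\nu$, extend $x$ by new independent variables, and let $y_\nu$ be a corresponding lift as in \ref{hensel}. Its weight over $K_\nu$ is
$$w_\nu=n\rho d_\nu-\trdeg_{K_\nu}K_\nu(x\bmod t_\nu^{\rho d_\nu})-\ord J(y_\nu).$$
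By the last assertion of \ref{hensel},
$$\dim_PM(B,\theta)\leq\sum_\nu\Big(\epsilon_\nu+\trdeg_{K_\nu}K_\nu(x\bmod t_\nu^{\rho d_\nu})+c\ord D(y_\nu)\Big).$$
As $\vdim P'=\vdim P$, this says that $\delta(y,b)\geq\sum_\nu(w_\nu-\epsilon_\nu)$.

We claim that $w_\nu\geq\epsilon_\nu$ for $\nu\neq0$. The point $q_\nu$ lies above $C^*$, where $X$ is proper. So $y_\nu=t_\nu^\beta\tilde y$, where $\tilde y$ is a point of $Y$ over a power series ring. The $f_i(y_\nu)$ are power series and the $f_i$ have no common zero on $Y$, so $\beta\geq0$. By (\ref{scale}) and (\ref{smooth}),
$$w_\nu\geq\beta+n-\trdeg_{K_\nu}K_\nu(\tilde y(0))\geq\beta.$$
This proves the claim unless $\beta=0$ and $\epsilon_\nu=1$. In that case $q_\nu$ lies above the generic point of $C$. The fibre of $Y$ at $q_\nu$ is irreducible, and $\Delta$ is nonzero on it and vanishes at $\tilde y(0)$. So the transcendence degree above is at most $n-1$, and $w_\nu\geq1$.

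Thus the term with $\nu=0$ is at most $\delta(y,b)$, and we take $y'=y_0$.
\end{proof}

\section{Proof of the theorem}

Fix a chart and an integer $\rho$ as in \ref{chart}. Let $B'\to B$ be a morphism of branches over $K$, compatible with the maps to $C$. Let $t$ and $u$ be the parameters of $B'$ and $B$. Then $u=\varepsilon t^e$ for a unit $\varepsilon\in\mathcal O(B')$. Choose distinct $a_1,\ldots,a_e\in K$, and put
$$\Lambda=K[[\tau,t]],\qquad t_i=t-a_i\tau.$$
We make $\Lambda$ a $K[[u]]$-algebra by setting $u=\varepsilon t_1\cdots t_e$. The completion of its local ring at $(t_i)$ is $K((\tau))[[u]]$, and $\Lambda/(\tau)$ is the completed local ring of $B'$ at $o_{B'}$.

\begin{lemma}\label{lemma1}
Let $(y_1,b_1),\ldots,(y_e,b_e)$ be marked arcs on $B$, and put $d_i=\ord\Delta(y_i)$. Let $\gamma\in Y(\Lambda[1/u])$ be a point over $C$ with the following properties:
\begin{enumerate}
\item[(a)] For each $i$ there is a unit $\lambda_i\in K((\tau))[[u]]$ such that, in the completion at $(t_i)$, the coordinates of $\gamma$ and of $\lambda_iy_i$ are congruent modulo $u^{\rho d_i}$.
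\item[(b)] The arc $y'=\gamma|_{\tau=0}$ on $B'$ lies in $U$.
\end{enumerate}
Then $(y',\sum b_i)$ is a marked arc on $B'$, and
$$\delta\Big(y',\sum_ib_i\Big)\leq\sum_i\delta(y_i,b_i).$$
\end{lemma}

\begin{proof}
Let $\Gamma\subset\mathbb A^1\times B'\times B$ be defined by $u=\varepsilon t_1\cdots t_e$, where $\tau$ is the coordinate on $\mathbb A^1$. It is \'etale over $\mathbb A^1\times B'$, so it is a smooth relative curve over $\mathbb A^1$. We map it to $C$ through $B$. Its completed local ring at $(0,o_{B'},o_B)$ is $\Lambda$. The functions $\theta_g=\prod_it_i^{b_i(g)}$ divide $\pi^{\rho-1}$. Put $M=M(\Gamma/\mathbb A^1,\theta)$.

The coordinates of $\gamma$ belong to $\Lambda[1/u]$, and by (a) they have no pole along any $t_i$. So they belong to $\Lambda$. For the same reason, $\theta_g$ divides $g(\gamma)$. Setting $\tau=0$, we see that $(y',\sum b_i)$ is a marked arc. By (b), $\Delta(\gamma)$ is not divisible by $\tau$. So $\Lambda/(\Delta(\gamma))$ is finite and flat over $K[[\tau]]$, and it defines a relative divisor $Q$ on $\Gamma_{K[[\tau]]}$ with $\mathcal O(jQ)=\Lambda/(\Delta(\gamma)^j)$ for all $j$. Thus $\gamma$ gives a $K[[\tau]]$-point of $M$.

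Let $P_0$ be its special point, and let $P_1$ be its generic point, viewed over an algebraic closure $\Omega$ of $K((\tau))$. The function $\vdim$ is locally constant. The local dimension of the fibres of $M\to\mathbb A^1$ is upper semicontinuous on $M$ by Chevalley's theorem \cite[13.1.3]{EGA}. Computing defects in the fibres, we get
$$\delta(P_0)\leq\delta(P_1).$$
By \ref{local}, $\delta(P_0)=\delta(y',\sum b_i)$, and $\delta(P_1)$ is a sum of contributions from the points of $Q_\Omega$.

Since $\pi$ divides $\Delta$, the divisor $Q_\Omega$ contains the $e$ points $t_i=0$. At the $i$-th of them, $\Gamma_\Omega\to B_\Omega$ is \'etale, $\theta_g$ has order $b_i(g)$, and $P_1$ is the jet of $\lambda_iy_i$. This point contributes $\delta(y_i,b_i)$. At any other point of $Q_\Omega$ the function $u$ is invertible. So $\gamma$ gives a point of $Y$ over the completed local ring of $\Gamma_\Omega$ there, and the contribution is at most $0$ by Lemma \ref{good}.
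\end{proof}

We use three special cases. They allow us to enlarge the field of an arc, to move the arc along a rational curve, and to merge two proportional arcs. We write $[y]$ for the image of $y$ in $X$.

\begin{lemma}\label{lemma2}
Let $(y,b)$ be a marked arc on a branch $B$ of degree $m$ over $K$, and put $E=K((u))$.

(i) If $B'\to B$ is a morphism of branches with ramification index $e$, then $\delta(y|_{B'},eb)\leq e\,\delta(y,b)$.

(ii) Let $\varphi:\mathbb P^1_E\to X_E$ be a morphism with $\varphi(0)=[y]$, and suppose that the points of $Y$ above $\varphi(\infty)$ lie in $U$. Then there is a marked arc $(y',b)$ on $B$ with $[y']=\varphi(\infty)$ and $\delta(y',b)\leq\delta(y,b)$.

(iii) Let $(y',b')$ be a marked arc on $B$ with $[y']=[y]$. Then there is a marked arc $(y'',b+b')$ on a branch of degree $2m$ such that
$$\delta(y'',b+b')\leq\delta(y,b)+\delta(y',b').$$
\end{lemma}

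\begin{proof}
(i) Apply Lemma \ref{lemma1} with every $(y_i,b_i)$ equal to $(y,b)$. Take for $\gamma$ the image of $y$ under $E\to\Lambda[1/u]$.

(ii) We have $\varphi^*\omega\cong\mathcal O(-a)$ with $a\geq0$. So $\varphi$ lifts to a morphism $\tilde\varphi:\mathbb A^2_E-\{0\}\to Y_E$ such that $\tilde\varphi(\lambda v)=\lambda^a\tilde\varphi(v)$. We normalize it so that $\tilde\varphi(1,0)=y$ and $[\tilde\varphi(0,1)]=\varphi(\infty)$. In Lemma \ref{lemma1}, take $B'=B$, $e=1$, $a_1=0$ and
$$\gamma=\tilde\varphi(\tau,u^j).$$
This is a point of $Y(\Lambda[1/u])$, because $u^j$ is invertible in $\Lambda[1/u]$. Over $K((\tau))((u))$ we have $\gamma=\tau^a\tilde\varphi(1,u^j/\tau)$. The coordinates of $\tilde\varphi(1,v)$ are polynomials in $v$ over $E$, so (a) holds with $\lambda_1=\tau^a$ once $j$ is large. The arc $\gamma|_{\tau=0}$ lies above $\varphi(\infty)$, so (b) holds.

(iii) Write $y'=\lambda y$ with $\lambda\in E^*$, and put $\beta=\ord\lambda$. Let $B'$ be the connected component of $\{u=t^2\}\subset\mathbb A^1\times B$ containing $(0,o_B)$. The function $t$ is \'etale on $B'$, also in characteristic $2$, and $B'$ is a branch of degree $2m$. In Lemma \ref{lemma1} we then have $u=t_1t_2$. Take $\gamma=t_1^\beta y$. In the completion at $(t_1)$, this is $t_2^{-\beta}u^\beta y$, a unit multiple of $y'$. In the completion at $(t_2)$, it is a unit multiple of $y$. Finally $\gamma|_{\tau=0}=t^\beta y$ lies in $U$.
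\end{proof}

\subsection{Proof of Theorem \ref{thm} (i)}
Any closed point of the generic fibre of $Y$ gives an arc on some branch. Scale it so that all $\ord f_i$ are nonnegative, and add independent variables to all sufficiently high coefficients of its \'etale coordinates. The result is admissible, so $w_0<\infty$.

Now let $y$ be admissible of degree $m$. To bound $w(y)$ from below, we may assume by (\ref{scale}) that $\min_i\ord f_i(y)<r$. For a subset $I\subset\{0,\ldots,N\}$ with $n$ elements, write $\bigwedge_{i\in I}df_i=J_I\eta$. The $J_I$ have no common zero on $Y$. So there are identities
$$f_i^a=\sum_IH_{iI}J_I,\qquad H_{iI}\in\mathcal O(Y).$$
Choose $a'$ such that every $\pi^{a'}H_{iI}$ is integral over $\mathcal O(C)[f_0,\ldots,f_N]$. Then $\ord H_{iI}(y)\geq-a'm$, and hence $\ord J_I(y)\leq ar+a'm$ for some $I$. The $f_i$ with $i\in I$ are \'etale coordinates at $y$. Their values are power series, so the corresponding $\kappa$ is nonnegative. Thus $w(y)\geq-(ar+a')m$. \qed

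\subsection{Proof of Theorem \ref{thm} (ii)}
We may add $T_0,\ldots,T_N$ to $\mathcal G$, with $\beta_i=0$ on the new elements. Let $B_i$ be the branch of $y_i$, with parameter $u_i$. Put
$$m_i=m(y_i),\qquad w_i=w(y_i),\qquad b_i(g)=\lceil\beta_i(g)m_i\rceil.$$
Choose an algebraically closed extension $K$ of $\bar k$ containing the coefficient fields of both arcs, and regard the $B_i$ as branches over $K$. Embed the two fields $K((u_i))$ in an algebraic closure of $K((\pi))$.

Over an algebraically closed field of any characteristic, any two points of a Fano variety are joined by a chain of rational curves. This is the theorem of Campana and Koll\'ar-Miyaoka-Mori; see \cite[V.2.13 and IV.3.5]{K1}. So there are a finite extension $E$ of $K((\pi))$ containing both $K((u_i))$, and morphisms $\varphi_1,\ldots,\varphi_l:\mathbb P^1_E\to X_E$, such that
$$\varphi_1(0)=[y_1],\qquad\varphi_\nu(\infty)=\varphi_{\nu+1}(0)\quad(\nu<l),\qquad\varphi_l(\infty)=[y_2].$$
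The elements of $E$ which are algebraic over $K(\pi)$ are dense in $E$. For the maximal separable subextension this follows from Krasner's lemma, and $E$ is the inverse image of that subextension under a power of Frobenius. Adjoin an algebraic uniformizer of $E$ to the compositum of the function fields of $B_1$ and $B_2$. We get a branch $B$ with completion $E$ which maps to both $B_i$. Let $m$ be its degree, and put $e_i=m/m_i$.

Choose a chart for which $U$ contains $y_1$, $y_2$ and a point above each $\varphi_\nu(\infty)$. We can arrange that its coordinates have nonnegative order on $y_1$ and $y_2$. This is automatic for $x$ and for the elements of $\mathcal G$, and the other generators may be multiplied by powers of $\pi$. In the case of $J$, this means replacing $\eta$ by $\pi^{-a}\eta$, which lowers every ratio $w(y)/m(y)$ by $a$ and so does not affect the assertion. Choose $\rho\geq 3$ with $b_i(g)\leq(\rho-1)m_i$ for all $i$ and $g$.

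Now each $(y_i,b_i)$ is a marked arc. By Proposition \ref{compare} (i) and Lemma \ref{lemma2} (i),
$$\delta(y_i|_B,e_ib_i)\leq e_iw_i.$$
Apply Lemma \ref{lemma2} (ii) successively to $\varphi_1,\ldots,\varphi_l$. We obtain a marked arc $(y_1',e_1b_1)$ on $B$, of defect at most $e_1w_1$, with $[y_1']=[y_2]$. By Lemma \ref{lemma2} (iii), there is a marked arc $(y'',e_1b_1+e_2b_2)$ of defect at most $e_1w_1+e_2w_2$ on a branch of degree $2m$. Proposition \ref{compare} (ii) then gives an admissible arc $y$ with
$$m(y)=2m,\qquad w(y)\leq e_1w_1+e_2w_2,\qquad\ord g(y)\geq e_1b_1(g)+e_2b_2(g).$$
Dividing by $2m$ gives the required inequalities. \qed

\subsection{Proof of Theorem \ref{thm} (iii)}
We verify four properties of heavy sets.

(a) \emph{The set $X_{o,\bar k}$ is heavy.} Applying part (ii) repeatedly with $y_1=y_2$, we find admissible arcs $y_\nu$ with $m(y_\nu)\to\infty$ and $w(y_\nu)/m(y_\nu)\to w_0$. The ring $\mathcal O(C)[f_0,\ldots,f_N]$ is the homogeneous coordinate ring of the closure of $X$. So there is an integer $a$ such that, for each generator $g$ of the ideal of $X_{o,\bar k}$, the function $g^a$ is divisible by $\pi$ in this ring. Hence $\ord g(y)\geq m(y)/a$ for every admissible arc $y$.

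(b) \emph{The empty set is not heavy.} Suppose $y$ is admissible of degree $m$, and $\ord f_i(y)\geq\epsilon m$ for all $i$. Put $\beta=\lfloor\epsilon m/r\rfloor$. Then $u^{-\beta}y$ is admissible, so $w(y)\geq w_0m+\beta$ by (\ref{scale}). Along a sequence of such arcs with $m\to\infty$, we get $\liminf w(y)/m\geq w_0+\epsilon/r$. This is larger than $w_0$ by part (i).

(c) \emph{If $Z\cup Z'$ is heavy, then $Z$ or $Z'$ is heavy.} Since $I_ZI_{Z'}\subset I_{Z\cup Z'}$, we have $\ord_Z+\ord_{Z'}\geq\ord_{Z\cup Z'}$. Replace $\epsilon$ by $\epsilon/2$ and pass to a subsequence.

(d) \emph{If $Z$ and $Z'$ are heavy, then so is $Z\cap Z'$.} Take defining sequences for $Z$ and $Z'$ with the same $\epsilon$. Apply part (ii) to their $\nu$-th terms, letting $\mathcal G$ consist of generators of $I_Z$ and of $I_{Z'}$. We get admissible arcs $y_\nu$ with $m(y_\nu)\to\infty$ and $w(y_\nu)/m(y_\nu)\to w_0$, on which every element of $I_Z+I_{Z'}$ has order at least $\epsilon m(y_\nu)/2$. A fixed power of $I_{Z\cap Z'}$ is contained in $I_Z+I_{Z'}$, so $Z\cap Z'$ is heavy.

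By (a), there is a minimal heavy closed subset $Z$. By (d), it is contained in every heavy set, and in particular in $X_{o,\bar k}$. It is nonempty by (b) and irreducible by (c).

Finally, let $\sigma\in\mathrm{Aut}(\bar k/k)$. In the definition of an arc, we may compose the embedding $\bar k\to K$ with $\sigma$. This does not change its degree, its weight or its admissibility, because $C$, $\pi$, $Y$, $\eta$ and the $f_i$ are defined over $k$. So $\sigma$ permutes the heavy sets, and it fixes the smallest one. Therefore $Z$ is the inverse image of a closed subset of $X_o$, and this subset is geometrically irreducible. \qed

\medskip
The method leaves the following problems open.

\begin{question}
(i) Does Theorem \ref{thm0} hold over a discrete valuation ring of mixed characteristic? The scheme in \ref{jets} uses divisors which move on a curve over a field, and we do not know a substitute for it.

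(ii) In characteristic $p$, can the generic fibre be any smooth projective separably rationally connected variety, without the assumption on the residue field in \cite{S1, S2}?

(iii) In characteristic $p$, is the smallest heavy subvariety rationally connected, as the results of \cite{HX} would suggest?
\end{question}

\end{document}
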